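# Langevin dynamics from the many-body Schrödinger equation, uniformly in time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A heavy quantum particle interacts through a smooth repulsive pair potential with an infinite ideal Fermi gas in three dimensions. The temperature, density, interaction and Planck's constant are fixed and arbitrary. We prove that, as the mass tends to infinity, the particle obeys the classical Langevin equation, with friction given by the quantum transport cross section. The convergence holds on the scale where friction and noise are of order one, for multi-time correlations, and uniformly over all times. For molecules we derive the Kramers equation with the electronic friction tensor, with a power-law error bound.

## 1. Introduction

Einstein's model of Brownian motion is a heavy particle in an ideal gas of light ones. In classical mechanics, its large-mass limit was identified as the Ornstein–Uhlenbeck process by Holley in one dimension and by Dürr, Goldstein and Lebowitz in three [1]. See [2] for later developments.

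In quantum mechanics the best previous results are of four kinds (see also the survey [3]).

* **Harmonic baths.** These go back to Ford–Kac–Mazur and Zwanzig, and Fokker–Planck limits were proved by Castella, Erdős, Frommlet and Markowich [4]. Hoel and Szepessy [5] ask for the Langevin potential and friction to be determined from quantum mechanics. They pass to a classical harmonic bath with linear coupling. For a mass ratio $m$ they obtain friction of size $m^{1/2}$ with error $O(m\log m^{-1})$. This holds on bounded time intervals, where friction is a vanishing correction.
* **Weak coupling to phonons.** Erdős derived a linear Boltzmann equation. De Roeck–Fröhlich and De Roeck–Kupiainen proved diffusion for a weakly coupled lattice particle with internal states [6].
* **A tracer in a quantum gas.** High-density limits give mean-field dynamics, free motion or an induced pair potential [7].
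* **Lindblad equations.** These agree with Fokker–Planck equations far beyond the Ehrenfest time [8], but Markovian dissipation is assumed from the outset.

For a heavy particle in a quantum gas at fixed coupling, the Langevin equation and its friction coefficient have long been derived formally [9]. They underlie "molecular dynamics with electronic friction". To my knowledge, no proof from the Schrödinger equation was known.

Theorem 1 gives such a proof. It is a quantum counterpart of the Dürr–Goldstein–Lebowitz theorem, and it is also uniform in time. Theorem 2 determines the potential and the full friction tensor of a molecule. In both results the gas remains quantum mechanical and the coupling is not small.

## 2. Model and results

Take $\hbar=1$ and give the gas particles mass $1/2$. There are $N$ heavy particles of mass $\varepsilon^{-2}$, with positions $X=(X_1,\dots,X_N)\in\mathbb R^{3N}$ and scaled momentum $p=-i\varepsilon\nabla_X$. Fix $\beta>0$, $\mu\in\mathbb R$ and pair potentials $0\le w_j\in C_c^\infty(\mathbb R^3)$. On $L^2(\mathbb R^3)$ put
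$$h_0=-\Delta-\mu,\qquad w_X(x)=\sum_jw_j(x-X_j),\qquad h=h_X=h_0+w_X .$$
On $L^2(\mathbb R^{3N})\otimes\mathcal F$, where $\mathcal F$ is the fermionic Fock space, put
$$H=\tfrac12p^2+U(X)+d\Gamma\big(h_X+L^{-2}|x|^2\big),\qquad \rho=\mathcal Z^{-1}e^{-\beta H},\qquad \operatorname{tr}\rho=1 .$$
Here $U\ge0$ is smooth, has polynomially bounded derivatives and grows at least linearly. The weak trap, with $L\ge1$, is a volume cutoff. We always let $L\to\infty$ first. The Fermi function is $n(E)=(1+e^{\beta E})^{-1}$.

For $G(X,p)=\int\tilde G(X,\xi)e^{i\xi\cdot p}d\xi$, with scalar or Fock-operator values, the Weyl quantization is
$$\operatorname{Op}(G)=\int T_\xi\,\tilde G(X,\xi)\,T_\xi\,d\xi,\qquad T_\xi=e^{i\xi\cdot p/2}.$$

### The Brownian particle

Let $N=1$ and let $w_1\not\equiv0$ be radial. Let $U(X)=V(\varepsilon X)$, where $V$ is a fixed potential with the properties required of $U$. No convexity is assumed. For $f\in C_c^\infty(\mathbb R^6)$ put
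$$\hat f=\operatorname{Op}\big(f(\varepsilon X,p)\big),\qquad \hat f(t)=e^{itH/\varepsilon^2}\hat fe^{-itH/\varepsilon^2}.$$
Let $\mathsf f$ be the scattering amplitude of $-\Delta+w_1$ at energy $k^2$, and $\sigma_{\rm tr}(k)=\int_{S^2}(1-\cos\vartheta)|\mathsf f|^2$ the transport cross section. Define
$$\gamma=\frac{\beta}{3\pi^2}\int_0^\infty k^5\,[n(1-n)](k^2-\mu)\,\sigma_{\rm tr}(k)\,dk. \tag{1}$$
Let $Z_t=(q_t,p_t)$ be the stationary solution of
$$dq=p\,dt,\qquad dp=-\nabla V(q)\,dt-\gamma p\,dt+\sqrt{2\gamma/\beta}\,dW, \tag{2}$$
with one-time law $\Pi\propto e^{-\beta(p^2/2+V(q))}dq\,dp$.

A finite sequence is *unimodal* if it is first nondecreasing and then nonincreasing. Unimodal sequences of times cover time-ordered correlations and the probabilities of successive measurements.

**Theorem 1.** *We have $\gamma>0$, and for all $f_1,\dots,f_m\in C_c^\infty(\mathbb R^6)$,*
$$\lim_{\varepsilon\to0}\ \sup_{(t_1,\dots,t_m)\ \mathrm{unimodal}}\ \limsup_{L\to\infty}\ \Big|\operatorname{tr}\big(\rho\,\hat f_1(t_1)\cdots\hat f_m(t_m)\big)-\mathbb E\prod_{j}f_j(Z_{t_j})\Big|=0 .$$

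For example, take the times $(0,t,0)$ and $b\in C_c^\infty$ with $\Pi(|b|^2)=1$. The nonequilibrium state $\hat b\rho\hat b^*$ then follows (2), with initial law $|b|^2\Pi$, uniformly for $0\le t<\infty$. In particular the particle thermalizes, up to an error vanishing with $\varepsilon$.

### Molecules

Now let $N$ be arbitrary, and allow $U$ to depend on $\varepsilon$. Write $\partial_a$, $1\le a\le3N$, for the $X$-derivatives, and sum over repeated indices. Put $F_a=-\partial_aw_X$ and $F_a(s)=e^{ish}F_ae^{-ish}$. Define
$$\lambda(X)=U(X)+\int_0^1\operatorname{tr}\big(n(h_0+rw_X)w_X\big)dr,$$
$$\kappa_{ab}(X)=\frac\beta2\int_{\mathbb R}\operatorname{tr}\big(n(h)F_a(s)(1-n(h))F_b\big)ds,$$
$$\mathcal A=p\cdot\nabla_X-\nabla\lambda\cdot\nabla_p,\qquad \mathcal S=\kappa_{ab}\big(\beta^{-1}\partial_{p_a}\partial_{p_b}-p_b\partial_{p_a}\big).$$

Fix $R$. Let $\mathcal D\subset\{|X|<\varepsilon^{-2},\ \max|X_i-X_j|<R\}$ be an open set such that, uniformly in $\varepsilon$,
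$$|\partial^\alpha U(X+X')|\le C_\alpha\langle X'\rangle^{C_\alpha}\qquad(X\in\mathcal D,\ X'\in\mathbb R^{3N},\ |\alpha|\ge1). \tag{3}$$
A *test symbol* is a smooth function supported in $\mathcal D\times\{|p|\le R\}$ that is bounded, with all its derivatives, uniformly in $\varepsilon$.

Let $m\ge0$, let $B_1,\dots,B_m$ be quantized test symbols, and let $s_1,\dots,s_m\ge0$ be unimodal. With $\sigma=\rho^{1/(m+1)}$, put for $t\ge0$
$$\varrho(t)=\sigma\prod_{j=1}^m\Big(e^{-i(t+s_j)H}B_je^{i(t+s_j)H}\,\sigma\Big),\qquad \langle G\rangle_t=\operatorname{tr}\big(\varrho(t)\operatorname{Op}(G)\big). \tag{4}$$
Then $\varrho$ solves the von Neumann equation, and $\|\varrho\|_1\le C$. The basic example is $\varrho(0)=\rho^{1/2}B\rho^{1/2}$.

**Theorem 2.** *Let $u_t$ be continuous and piecewise $C^1$ in $t$, with $u_t$ and $\varepsilon^{-1}\partial_tu_t$ test symbols uniformly in $t$. For small $\varepsilon$ and all $0\le t_1\le t_2$,*
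$$\limsup_{L\to\infty}\Big|\langle u_{t_2}\rangle_{t_2}-\langle u_{t_1}\rangle_{t_1}-\int_{t_1}^{t_2}\big\langle(\partial_t+\varepsilon\mathcal A+\varepsilon^2\mathcal S)u_t\big\rangle_t\,dt\Big|\le C\varepsilon^{1/25}\big(\varepsilon+\varepsilon^2(t_2-t_1)\big).$$
*The constant is independent of $\varepsilon$, $t_1$, $t_2$ and the $s_j$.*

The error is thus of smaller order than the friction term on every interval of length at least $\varepsilon^{-1}$, however late or long.

To compare with [5], fix $U$ and $f\in C_c^\infty$, and put
$$f_t=e^{t\mathcal A}f+\varepsilon\int_0^te^{(t-r)\mathcal A}\mathcal Se^{r\mathcal A}f\,dr .$$
For bounded $t$ and large $R$ this is a test symbol, by Lemma 3 below. It solves the backward Langevin equation $\partial_tf_t=(\mathcal A+\varepsilon\mathcal S)f_t$ up to $O(\varepsilon^2)$. Theorem 2 gives $\langle f\rangle_{t/\varepsilon}=\langle f_t\rangle_0+O(\varepsilon^{1+1/25})$, which resolves the order-$\varepsilon$ correction to Hamiltonian dynamics.

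**Scope.** We treat one particle or one bounded cluster, with states prepared from equilibrium by acting on the heavy particles. Coulomb forces and interactions within the gas are not covered. Theorem 1 has no rate. For molecules, it is the equation that is controlled for all times; we do not claim the same for its solutions.

**Method.** The main step is a proof of molecular chaos, Proposition 7. We move a field operator once around the product (4), as in Gaudin's proof of Wick's theorem [10]. An incoming wave meets the heavy particle along this path only if the particle outruns it. The Gibbs factors exclude this, uniformly in time. The perturbed test function method [11] then gives Theorem 2.

**Conventions.** Constants are independent of $\varepsilon$, $L$ and all times. For operators, $\|\cdot\|_r$ is the Schatten norm. For a test symbol $v$ we constantly use
$$|\langle vG\rangle_t|\le C\sup_{X\in\mathcal D}\|G(X)\|. \tag{5}$$
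At fixed $\varepsilon$ and bounded times, the one-particle functions in Sections 5 and 6 stay in bounded sets of Schwartz space. The trap therefore contributes $O(L^{-2})$ there, and we omit these terms.

## 3. One-body estimates

Fix a real $\varphi\in C_c^\infty$ equal to $1$ on the supports of the $w_j$. For $X\in\overline{\mathcal D}$, let $\mathcal B=\mathcal B_X$ be a ball of fixed radius about $X_1$ whose interior contains the supports of all $\varphi(\cdot-X_j)$.

Since $w_X\ge0$, the operator $-\Delta+w_X$ has no eigenvalue and no zero-energy resonance. The local decay theorem of Jensen and Kato [12] gives the case $\alpha=0$ of
$$\|1_{\mathcal B}\,(\partial_X^\alpha e^{ish})\,1_{\mathcal B}\|\le C_\alpha\langle s\rangle^{-3/2}. \tag{6}$$
The convolution of $\langle s\rangle^{-3/2}$ with itself is $O(\langle s\rangle^{-3/2})$. By the Dyson series, the bound is therefore stable under small bounded changes of the potential inside $\mathcal B$. Our potentials form a compact family modulo translations, so the bound is uniform in $X$. The case $\alpha\ne0$ follows by iterating
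$$\partial_ae^{ish}=-i\int_0^se^{i(s-r)h}F_ae^{irh}dr. \tag{7}$$

For $0\le\nu\le\beta$ let $\psi_\nu(E)=e^{-\nu E}/(1+e^{-\beta E})$, so that $\psi_0=1-n$ and $\psi_\beta=n$. The resolvent and Duhamel identities give, for bounded $h-h'$,
$$n(h)-n(h')=-\int_0^\beta\psi_{\beta-\nu}(h)\,(h-h')\,\psi_\nu(h')\,d\nu. \tag{8}$$

**Lemma 3.** *Let $\Phi_{ab}(s,\nu)=\operatorname{tr}(\psi_{\beta-\nu}(h)F_a(s)\psi_\nu(h)F_b)$. Then $|\Phi_{ab}(s,\nu)|\le C\langle s\rangle^{-6/5}$ and*
$$\int_0^\infty\!\!\int_0^\beta\Phi_{ab}(s,\nu)\,d\nu\,ds=\kappa_{ab}=\frac\beta2\int_0^\infty\big(\Phi_{ab}(s,0)+\Phi_{ba}(-s,0)\big)ds. \tag{9}$$
*The matrix $\kappa$ is real, symmetric and nonnegative. Both $\kappa$ and $\lambda$ are smooth, and $\partial_a\lambda=\partial_aU-\operatorname{tr}(n(h)F_a)$.*

*Proof.* On the spectrum $[-\mu,\infty)$, one of $\psi_\nu,\psi_{\beta-\nu}$ agrees with a function $\psi$ from a bounded set of Schwartz functions. Let $\chi$ be a smooth cutoff supported in $\mathcal B$ and equal to $1$ on $\operatorname{supp}w_X$. Put $A=\chi\psi(h)e^{\pm ish}\chi$.

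By (6) and Fourier inversion, $\|\partial_X^\alpha A\|\le C\langle s\rangle^{-3/2}$. Writing $\psi(h)=(h+\mu+1)^{-K}\tilde\psi(h)$ shows that $\partial_X^\alpha A:L^2\to H_0^{2K}(\mathcal B)$ has norm $O(\langle s\rangle^{|\alpha|})$. Its $j$-th singular value is therefore at most
$$C\min\big(\langle s\rangle^{-3/2},\langle s\rangle^{|\alpha|}j^{-2K/3}\big).$$
Taking $K$ large gives $\|\partial_X^\alpha A\|_1\le C\langle s\rangle^{-6/5}$. This bounds $\Phi$. With (6), it also shows that $\kappa$ and $\operatorname{tr}(n(h)F_a)$ are smooth.

Since $h$ and $F_a$ are real, transposition gives $\Phi_{ab}=\Phi_{ba}$. Cyclicity of the trace then gives $\Phi(s,\nu)=\Phi(-s,\beta-\nu)$. Also $\Phi$ is analytic in $s-i\nu$, so $\int_{\mathbb R}\Phi(s,\nu)ds$ does not depend on $\nu$. These facts give (9). The function $\Phi(\cdot,0)$ is of positive type, so $\kappa\ge0$.

By (8), the derivative of $w\mapsto\operatorname{tr}(n(h_0+w)w')$ in a direction $w''$ is symmetric in $w',w''$. Hence
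$$\partial_a(\lambda-U)=\int_0^1\frac d{dr}\Big[r\operatorname{tr}\big(n(h_0+rw_X)\partial_aw_X\big)\Big]dr=-\operatorname{tr}(n(h)F_a).\qquad\square$$

Call a smooth function $g(X,x)$ *local* if it vanishes for $x\notin\mathcal B_X$ and $\|\partial_X^\alpha g\|_{L^2_x}\le C_\alpha$ on $\mathcal D$. A *wave* is a family
$$f_s=e^{ish_0}g+\int_0^se^{i(s-r)h_0}g_r\,dr,\qquad s\ge0,$$
where $g$ and $\langle r\rangle^{3/2}g_r$ are uniformly local. Waves are bounded in $L^2$, and their $X$-derivatives are waves. If $g$ is local, then $e^{ish}g$ is a wave by (6), with $g_r=iw_Xe^{irh}g$.

The operators $\psi_\nu(h_0)$ are convolutions with measures of uniformly bounded mass. The free dispersive estimate and (8) therefore give
$$\|1_{\mathcal B}\psi_\nu(h_0)f_s\|+\|(n(h)-n(h_0))f_s\|\le C\langle s\rangle^{-3/2}. \tag{10}$$

For $y\in\mathcal D$ define
$$\mathcal N_y(f)=\sup_{s'\ge0,\ 0\le\nu\le\beta,\ x}\ \langle s'\rangle^{3/2}\exp\Big(-\frac{|x-y_1|}{1+\varepsilon s'}\Big)\,\big|(e^{is'h_0}\psi_\nu(h_0)f)(x)\big| .$$
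Call an $X$-dependent Schwartz function $f$ *incoming* if $\|\partial^\alpha f(y)\|\le C_\alpha$ and $\mathcal N_y(\partial^\alpha f(y))=O(\varepsilon^\infty)$ for every $\alpha$, uniformly in $y\in\mathcal D$.

**Lemma 4.** *If $f$ is a wave and $\varepsilon^{-1/4}\le s\le\varepsilon^{-1}$, then $f_s=f^{\rm in}+e$ with $f^{\rm in}$ incoming and $\|e\|\le Cs^{-3/5}$, uniformly in $s$.*

*Proof.* Let $\eta=s^{-2/5}$ and $k=-i\nabla_x$. Let $\chi\in C_c^\infty$ equal $1$ on the unit ball. Set
$$f^{\rm in}=(1-\chi(k/\eta))\Big(e^{ish_0}g+\int_0^{s/2}e^{i(s-r)h_0}g_r\,dr\Big).$$
The discarded low frequencies have norm $O(\eta^{3/2})=O(s^{-3/5})$, because local functions are bounded in $L^1$. By free local decay, the discarded integral over $[s/2,s]$ has squared norm at most
$$Cs^{-3}\iint_{[s/2,s]^2}\langle r-r'\rangle^{-3/2}dr\,dr'\le Cs^{-2}.$$

The construction commutes with $X$-derivatives, so it remains to bound $\mathcal N_y(f^{\rm in})$. The function $e^{is'h_0}\psi_\nu(h_0)f^{\rm in}$ is a superposition, of bounded total mass, of local functions convolved with kernels
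$$I_r(x)=\int e^{ik\cdot x+irk^2}\psi_\nu(k^2-\mu)(1-\chi(k/\eta))\,dk,\qquad r\ge s'+s/2.$$
The amplitude is the Fourier transform of a measure of bounded mass, so $|I_r|\le Cr^{-3/2}$ everywhere.

If $|x|\le\eta r$, the phase gradient is at least $r|k|$ on the support of the amplitude. The amplitude has $\alpha$-th derivatives $O(|k|^{-|\alpha|})$. Each integration by parts thus gains $(rk^2)^{-1}$, and
$$|I_r(x)|\le C_K(\eta^2r)^{-K}\le C_K'r^{-K/5}.$$
Since $r\ge\varepsilon^{-1/4}/2$, this handles the points with $|x-y_1|\le\eta r/2$.

At the remaining points we use $|I_r|\le Cr^{-3/2}$. There the exponential weight is at most $\exp(-\frac14\min(\eta r,\eta/\varepsilon))\le\exp(-c\varepsilon^{-3/20})$. $\square$

## 4. Two estimates on the Gibbs operator

For $0<\theta\le1$ put $\|A\|_{(\theta)}=\|A\rho^\theta\|_{1/\theta}$. By Hölder's inequality this is at most $\|A\|$ and is nonincreasing in $\theta$. The field operators satisfy $\|a(f)\|=\|f\|$. For Schwartz $f$,
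$$[H,a^*(f)]=a^*\big((h_0+L^{-2}|x|^2+w_X)f\big). \tag{11}$$

Each derivative $\partial_X^\alpha w_X$ with $\alpha\ne0$ has the form $b_X=b(\cdot-X_j)$. We truncate it at momentum
$$J=\varepsilon^{-1/600}.$$
With $e_k=\varphi(x-X_j)e^{ik\cdot x}$, set
$$b_X^J=(2\pi)^{-6}\iint_{|k|,|k'|\le J}\widehat{b_X}(k-k')\,|e_k\rangle\langle e_{k'}|\,dk\,dk'. \tag{12}$$
Without the cutoff, this integral equals $b_X$. The operator $b_X^J$ is self-adjoint. Since $\hat b$ decays rapidly, it is an integral of total mass $O(J^3)$ of operators $|g\rangle\langle g'|$ with $g,g'$ uniformly local. Since $\|e_k\|_{H^{-K}}\le C_K\langle k\rangle^{-K}$, we also have
$$\|\psi(h)(b_X-b_X^J)\|_1=O(\varepsilon^\infty)\qquad\text{for Schwartz }\psi. \tag{13}$$

**Lemma 5.** *Fix $\theta$. Uniformly over balls $D\subset\mathbb R^{3N}$ of radius $\varepsilon^{-2}$ and shifts $X'$,*
$$\|1_D(X)\,d\Gamma(b_{X+X'}-b^J_{X+X'})\|_{(\theta)}=O(\varepsilon^\infty),\qquad \|1_D(X)\,d\Gamma(b_{X+X'})\|_{(\theta)}\le CJ^3 .$$

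*Proof.* We first show by induction on $K$ that, for every $\theta$,
$$\|a(f)\|_{(\theta)}\le C_{K,\theta}\|f\|_{H^{-K}}. \tag{14}$$
This is clear for $K=0$. Suppose it holds for $K$, and let $\chi_X(x)$ be a function such that $\sup_X|\widehat{\chi_X}|$ decays rapidly. Fourier expansion of $\chi_X$ gives
$$\|a(\chi_Xf)\|_{(\theta)}\le C\|f\|_{H^{-K}}. \tag{15}$$
Put $h_L=h_0+L^{-2}|x|^2$ and $\nu=\theta\beta/2$. By (11),
$$a(f)e^{-\nu H}=e^{-\nu H}a(e^{-\nu h_L}f)-\int_0^\nu e^{-rH}a(w_Xe^{-rh_L}f)e^{-(\nu-r)H}dr .$$
Multiply on the right by $\mathcal Z^{-\theta}e^{-\nu H}$ and apply Hölder's inequality:
$$\|a(f)\|_{(\theta)}\le\|e^{-\nu h_L}f\|+\int_0^\nu\|a(w_Xe^{-rh_L}f)\|_{(\theta/2)}dr .$$
Mehler's formula reads $e^{-rh_L}=e^{r\mu}e^{-c|x|^2}e^{r'\Delta}e^{-c|x|^2}$, with $0\le c\le1$ and $r'\ge r$. So for $r\le\beta$ this operator gains $j$ Sobolev derivatives at cost $Cr^{-j/2}$, uniformly in $L$. Together with (15), this proves (14) for $K+1$.

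For $X\in D$, the function $e_k$ at the configuration $X+X'$ is unchanged by multiplication with a fixed smooth cutoff to a ball of radius $O(\varepsilon^{-2})$. Apply (15) to this cutoff times $e^{ik\cdot x}$. It gives $\|1_Da(e_k)\|_{(\theta)}\le C_K\varepsilon^{-3}\langle k\rangle^{-K}$ for every $K$. Integrating over the region omitted in (12) proves the first claim. The second follows from $\|d\Gamma(b^J)\|\le CJ^3$. $\square$

The next lemma says that the heavy particles are slow. It combines Davies' exponential weights with the exterior-power proof of $\|e^A\|_r\le\|e^{\operatorname{Re}A}\|_r$; see [13].

**Lemma 6.** *Let $\phi(X)$ be real, bounded and $\ell$-Lipschitz. For $z=\nu+is$ with $0<\nu\le\beta$,*
$$\|e^{\phi}e^{-zH}e^{-\phi}\|_{\beta/\nu}\le e^{c}\mathcal Z^{\nu/\beta},\qquad c=\frac{\varepsilon^2\ell^2|z|^2}{2\nu}.$$

*Proof.* Conjugation by $e^\phi$ replaces $p$ by $p+i\varepsilon\nabla\phi$. Completing the square gives, as quadratic forms,
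$$\operatorname{Re}\big(ze^\phi He^{-\phi}\big)=\nu\,e^{is\phi/\nu}He^{-is\phi/\nu}-\frac{\varepsilon^2|z|^2}{2\nu}|\nabla\phi|^2 .$$
Let $E_1\le E_2\le\cdots$ be the eigenvalues of $H$. On the $j$-th exterior power of the full Hilbert space, the sum of $j$ copies of this form is at least $\sum_{i\le j}(\nu E_i-c)$.

Differentiate squared norms along the $j$-th exterior power of the semigroup $e^\phi e^{-rzH}e^{-\phi}$, $0\le r\le1$. At $r=1$ its norm is at most $\prod_{i\le j}e^{c-\nu E_i}$. That norm is the product of the $j$ largest singular values of $e^\phi e^{-zH}e^{-\phi}$. Such weak logarithmic majorization implies the corresponding inequality for every Schatten norm. $\square$

## 5. Molecular chaos

Write $n_0=n(h_0)$, and let $\{\cdot,\cdot\}$ denote the anticommutator.

**Proposition 7.** *Let $v$ be a test symbol and $f$ incoming. Let $G(X)$ be a Fock operator that is uniformly bounded with all its $X$-derivatives. Uniformly in $t\ge0$ and in the $s_j$,*
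$$\langle v\,a^*(f)G\rangle_t=\langle v\{a^*(n_0f),G\}\rangle_t+O(\varepsilon^\infty),$$
$$\langle v\,G\,a(f)\rangle_t=\langle v\{G,a(n_0f)\}\rangle_t+O(\varepsilon^\infty).$$

*Proof.* The class (4) is closed under adjoints, so it suffices to prove the first identity.

*Step 1: a fixed wave function.* Let $f$ be independent of $X$. Let $y\in\mathcal D$, and let $1_y$ be the indicator of a ball of fixed radius about $y$. We claim that
$$\big\|1_y\big(\varrho\,a^*((1-n_0)f)-a^*(n_0f)\,\varrho\big)1_y\big\|_1\le C\mathcal N_y(f)+O(\varepsilon^\infty)\|f\|. \tag{16}$$

Restrict the integral defining each $B_j$ to $|\xi|\le\varepsilon^{-1}$. This changes $\varrho$ by $O(\varepsilon^\infty)$ in trace norm. Afterwards $\|e^\phi B_je^{-\phi}\|\le C$ for all bounded $1$-Lipschitz $\phi$.

Write $\varrho=\mathcal Z^{-1}e^{-z_0H}B_1e^{-z_1H}\cdots B_me^{-z_mH}$, where $\operatorname{Re}z_j=\beta/(m+1)$ and $\sum z_j=\beta$. Form a path from $0$ to $\beta$ by traversing $z_m,\dots,z_0$ in turn. Within each $z_j$, traverse half its real part, then its imaginary part, then the other half.

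Write points of this path as $\zeta=\nu-is$. By unimodality, $s$ rises monotonically from $0$ and then falls monotonically to $0$. Hence
$$\int\langle s\rangle^{-3/2}|d\zeta|\le C,$$
whatever the times are.

Put $f_\zeta=e^{-\zeta h_0}(1-n_0)f=e^{ish_0}\psi_\nu(h_0)f$. It equals $(1-n_0)f$ at $\zeta=0$ and $n_0f$ at $\zeta=\beta$. Cutting the product at $\zeta$ gives $\mathcal Z\varrho=M_\zeta M'_\zeta$. Differentiate $M_\zeta a^*(f_\zeta)M_\zeta'$ along the path, using (11) and the fact that the $B_j$ commute with the fields. This gives
$$a^*(n_0f)\varrho-\varrho\,a^*((1-n_0)f)=\mathcal Z^{-1}\int M_\zeta\,a^*(w_Xf_\zeta)\,M'_\zeta\,d\zeta. \tag{17}$$

Fix $\zeta$. Let $\ell=(1+\varepsilon s)^{-1}$ and $\phi=\ell\min(|X-y|,R_1)$, where $R_1$ will tend to infinity.

Suppose $\zeta$ is on the rising part. Every factor $e^{-zH}$ of $M'_\zeta$ either has $z$ real, or has $\operatorname{Re}z\ge\beta/(2m+2)$ and $|\operatorname{Im}z|\le s$. Since $\varepsilon\ell(1+s)\le1$, Lemma 6 applies to each factor with $c\le C$. We write
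$$M'_\zeta1_y=e^{-\phi}\,(e^\phi M'_\zeta e^{-\phi})\,e^\phi1_y .$$
On the falling part we treat $1_yM_\zeta$ in the same way.

Now apply Hölder's inequality to the whole product. The powers of $\mathcal Z$ cancel exactly. Letting $R_1\to\infty$, the localized integrand of (17) has trace norm at most
$$C\sup_Xe^{-\ell|X-y|}\|w_Xf_\zeta\|\le C\langle s\rangle^{-3/2}\mathcal N_y(f).$$
The last inequality holds because $|x-y_1|\le C+|X-y|$ on the support of $w_X$. Integration proves (16).

*Step 2: dependence on $X$.* We must show that
$$\big\langle v\big[a^*((1-n_0)f)G-Ga^*(n_0f)\big]\big\rangle_t=O(\varepsilon^\infty).$$
The region $|\xi|>\varepsilon^{-1}$ of the quantization is negligible. By a smooth partition of unity, split $v$ into $O(\varepsilon^{-6N})$ pieces, each supported in a unit cube $\mathsf C$ in $X$.

For one piece and fixed $\xi$, let $\Xi(X)$ be $\tilde v(X,\xi)$ times the square bracket. Then
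$$\Xi(X)=\int_{\mathsf C}1_{\{X\in\mathsf C,\ X\ge y\}}\ \partial_1\cdots\partial_{3N}\Xi(y)\,dy,$$
where $X\ge y$ is meant coordinatewise. By the Leibniz rule, the derivative is a sum of brackets of the same form, with $f$ and $G$ replaced by $\partial^\alpha f(y)$ and $\partial^{\alpha'}G(y)$. These no longer depend on the operator $X$.

The operator $T_\xi1_{\{X\in\mathsf C,\,X\ge y\}}T_\xi$ commutes with the fields. It is unchanged by multiplication with $1_y$ on either side, if the radius of that ball is large enough. By cyclicity of the trace and (16), every term is $O(\varepsilon^\infty)$. The number of cubes and the volume of the $\xi$-region are polynomial in $\varepsilon^{-1}$, so the total is $O(\varepsilon^\infty)$. $\square$

## 6. Proof of Theorem 2

We drop the subscript $t$. Put
$$\delta G=i[d\Gamma(h),G],\qquad \mathbf F_a=-\partial_aU+d\Gamma(F_a^J).$$

**Lemma 8.** *Let $v$ be a test symbol. Let $G(X)$ be a number-conserving polynomial in fields whose Schwartz wave functions depend smoothly on $X$, or an integral of such polynomials. Then*
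$$\frac d{dt}\langle vG\rangle=\langle v\,\delta G\rangle+\varepsilon\langle p\cdot\nabla_X(vG)\rangle+\frac\varepsilon2\langle\partial_{p_a}v\,\{\mathbf F_a,G\}\rangle+O\big(\varepsilon^2J^3\sup\|G\|\big). \tag{18}$$
*For $G=1$ the error is $O(\varepsilon^3J^3)$. Moreover,*
$$\|[H,\operatorname{Op}(v)]\|_{(\theta)}\le C_\theta\,\varepsilon J^3,\qquad\|\dot\varrho\|_1\le C\varepsilon J^3. \tag{19}$$

*Proof.* Write $H=p^2/2+\mathcal E(X)$ and $\mathcal E_\pm=\mathcal E(X\pm\varepsilon\xi/2)$. The exact commutator is
$$i[H,\operatorname{Op}(vG)]=\varepsilon\operatorname{Op}(p\cdot\nabla_X(vG))+i\int T_\xi\,\tilde v\,(\mathcal E_-G-G\mathcal E_+)\,T_\xi\,d\xi .$$
In each particle-number sector this holds as forms on the core $C_c^\infty$, and the right side is bounded. At finite $L$ the particle number has all moments in $\rho$, so the identity may be traced against $\varrho$.

Expand $\mathcal E_\pm$ to first order, and note that $i\xi_a\tilde v$ corresponds to $\partial_{p_a}v$. In each term, the unbounded factor $d\Gamma(\partial^\alpha w)$ is separated from an outer factor $\sigma$ of $\varrho$ only by a translation. Lemma 5 and (3) therefore bound the remainders and allow us to replace $F$ by $F^J$. This gives (18). If $G=1$, the second-order terms of $\mathcal E_--\mathcal E_+$ cancel.

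The same formula with a first-order remainder gives the first bound in (19). The second follows by differentiating each factor in (4). $\square$

Let $\omega=\omega_X$ be the gauge-invariant quasi-free state with $\omega(a^*(f)a(f'))=(f',n(h)f)$. Thus $\omega(G)$ is a scalar function of $X$.

**Lemma 9.** *Let $v$ be a test symbol.*

*(a) Let $P=a^*(f_s)a(f_s')$, where $f,f'$ are waves and $\varepsilon^{-1/4}\le s\le\varepsilon^{-1}$. Let $Y=1$, or $Y=a^*(g)a(g')$ with $g,g'$ local. Then*
$$|\langle v(P-\omega(P))Y\rangle|+|\langle vY(P-\omega(P))\rangle|\le Cs^{-6/5}.$$

*(b) Let $G$ be a product of one or two factors $a^*(e^{ish}g)a(e^{is'h}g')$, with local functions and with times in $[0,\varepsilon^{-9/10}]$. Then*
$$|\langle v(G-\omega(G))\rangle|\le C\varepsilon^{3/10}.$$

*Proof.* (a) By (10), $\|[P,Y]\|\le Cs^{-3/2}$, so one ordering suffices. Decompose $f_s=f^{\rm in}+e$ and $f'_s=f'^{\rm in}+e'$ by Lemma 4:
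$$P=a^*(f^{\rm in})a(f_s')+a^*(e)a(f'^{\rm in})+a^*(e)a(e').$$
Take $s'=0$ in the definition of $\mathcal N_y$. It shows that incoming functions, and their images under $n_0$, are $O(\varepsilon^\infty)$ on $\mathcal B$. Their fields thus commute with $Y$ up to $O(\varepsilon^\infty)$.

Proposition 7 now replaces the first two terms of $P$ by the scalar
$$(f_s',n_0f^{\rm in})+(f'^{\rm in},n_0e)=(f'_s,n_0f_s)-(e',n_0e).$$
Both $(e',n_0e)$ and the third term of $P$ are $O(\|e\|\|e'\|)=O(s^{-6/5})$. Finally, (10) replaces $n_0$ by $n(h)$.

(b) Let $G_r$ be $G$ with all times increased by $r$. Then $\partial_rG_r=\delta G_r$, $\omega(G_r)=\omega(G)$ and $\|G_r\|+\|\nabla_XG_r\|\le C$. By (18) and (19), $|\langle v\,\delta G_r\rangle|\le C\varepsilon J^3$. So replacing $G$ by $G_r$, with $r=\varepsilon^{-1/2}$, costs $O(\varepsilon^{1/2}J^3)$.

Next replace each wave in $G_r$ by its incoming part, at cost $O(r^{-3/5})=O(\varepsilon^{3/10})$. Proposition 7 and the anticommutation relations reduce the result to its Wick contractions with covariance $n_0$. Restoring the waves and using (10) turns these into $\omega(G_r)$, again at cost $O(\varepsilon^{3/10})$. $\square$

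*Proof of Theorem 2.* Set
$$\tau=\varepsilon^{-9/10},\qquad Q_a(s)=d\Gamma(e^{ish}F_a^Je^{-ish})-\operatorname{tr}(n(h)F_a^J),\qquad C_a=\int_0^\tau Q_a(s)\,ds .$$
Then $\omega(Q_a(s))=0$, $\delta C_a=Q_a(\tau)-Q_a(0)$ and $\|C_a\|\le CJ^3\tau$.

By (8) and Wick's rule, with errors $O(\varepsilon^\infty)$ from (13),
$$\omega(\partial_bQ_a(s))=-\operatorname{tr}\big(\partial_bn(h)\,F_a(s)\big)=-\int_0^\beta\Phi_{ab}(s,\nu)\,d\nu,$$
$$\omega(\{\mathbf F_b,Q_a(s)\})=\Phi_{ab}(s,0)+\Phi_{ba}(-s,0). \tag{20}$$
The first identity comes from differentiating $\omega_X(Q_a(s))=0$ in $X$.

We claim that for each $G\in\{Q_a(s),\ \partial_bQ_a(s),\ \{\mathbf F_b,Q_a(s)\}\}$ and $0\le s\le\tau$,
$$|\langle v(G-\omega(G))\rangle|\le CJ^6\min(\varepsilon^{3/10},s^{-6/5}). \tag{21}$$
To see this, expand each $F^J$ by (12), and absorb $\partial_bU$ into $v$.

* For $s\ge\varepsilon^{-1/4}$, apply Lemma 9(a). Here we use that derivatives of waves are waves, and that $\omega(\{\mathbf F_b,Q_a(s)\})=O(s^{-6/5})$ by (20).
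* For $s\le\varepsilon^{-1/4}$, apply Lemma 9(b). By (6) and (7), $\partial_b(e^{ish}g)$ is a superposition of bounded total mass of functions $e^{is'h}g'$, with $s'\le s$ and $g'$ local.

The right side of (21) has integral $O(J^6\varepsilon^{1/20})=O(\varepsilon^{1/25})$. By (20) and Lemma 3, the following therefore hold up to $O(\varepsilon^{1/25})$:
$$\langle vC_a\rangle=0,\qquad\langle v\,\partial_bC_a\rangle=-\langle v\kappa_{ab}\rangle,\qquad\tfrac12\langle v\{\mathbf F_b,C_a\}\rangle=\beta^{-1}\langle v\kappa_{ab}\rangle. \tag{22}$$

First let $u$ be independent of time. Since $\mathbf F_a=-\partial_a\lambda+Q_a(0)+O(\varepsilon^\infty)$, Lemma 8 gives
$$\frac d{dt}\langle u\rangle=\varepsilon\langle\mathcal Au\rangle+\varepsilon\langle\partial_{p_a}u\,Q_a(0)\rangle+O(\varepsilon^3J^3).$$
It also gives
$$\begin{aligned}\frac d{dt}\,\varepsilon\langle\partial_{p_a}u\,C_a\rangle={}&\varepsilon\langle\partial_{p_a}u\,(Q_a(\tau)-Q_a(0))\rangle+\varepsilon^2\langle(p\cdot\nabla_X\partial_{p_a}u)\,C_a\rangle\\&+\varepsilon^2\langle p_b\,\partial_{p_a}u\,\partial_bC_a\rangle+\frac{\varepsilon^2}2\langle\partial_{p_a}\partial_{p_b}u\,\{\mathbf F_b,C_a\}\rangle+O(\varepsilon^3J^6\tau).\end{aligned}$$
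Add the two equations. The terms with $Q_a(0)$ cancel. By (21), the term with $Q_a(\tau)$ is $O(\varepsilon J^6\tau^{-6/5})=O(\varepsilon^{2.07})$. The last remainder is $O(\varepsilon^{2.09})$. By (22),
$$\frac d{dt}\big\langle u+\varepsilon\,\partial_{p_a}u\,C_a\big\rangle=\langle(\varepsilon\mathcal A+\varepsilon^2\mathcal S)u\rangle+O(\varepsilon^{2+1/25}).$$
Also by (22), the corrector $\varepsilon\langle\partial_{p_a}u\,C_a\rangle$ is $O(\varepsilon^{1+1/25})$.

If $u$ depends on time, there are two further terms. One is $\langle\partial_tu\rangle$. The other is $\varepsilon\langle\partial_{p_a}\partial_tu\,C_a\rangle=O(\varepsilon^{2+1/25})$. Integration from $t_1$ to $t_2$ proves the theorem. $\square$

## 7. Proof of Theorem 1

In this section $o(1)$ refers to the limit in Theorem 1, and $\langle g\rangle$ means $\langle g(\varepsilon X,p)\rangle$. We take $\mathcal D=\{|X|<R/\varepsilon\}$ with $R$ large, so (3) holds.

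**Step 1: the coefficients.** By translation and rotation invariance, $\lambda-U$ is constant and $\kappa$ is a constant scalar.

We use stationary scattering theory [14]. In the incoming spectral representation of $h$, the operator $F_a$ has a continuous kernel $F_a(E,E')$ of Hilbert–Schmidt operators on $L^2(S^2)$. Hence
$$\operatorname{tr}\kappa=\pi\beta\int [n(1-n)](E)\sum_a\|F_a(E,E)\|_2^2\,dE .$$
The momentum $k_a=-i\partial_{x_a}$ satisfies $\frac d{ds}e^{ish}k_ae^{-ish}=-F_a(s)$. Integrating over $\mathbb R$ gives
$$2\pi F_a(E,E)=k_a-S(E)^*k_aS(E),$$
where $S(E)$ is the scattering matrix. At $E=k^2-\mu$, the kernel of $S-1$ is $ik\mathsf f/2\pi$. Therefore
$$\sum_a\|2\pi F_a(E,E)\|_2^2=\sum_a\|[k_a,S]\|_2^2=\frac{2k^4}\pi\sigma_{\rm tr}(k).$$
This gives $\kappa=\gamma I$ with $\gamma$ as in (1).

The amplitude is continuous, and its forward value tends to $-(4\pi)^{-1}\int w_1\ne0$ at high energy. So $\gamma>0$. On functions of $(\varepsilon X,p)$ we now have $\varepsilon\mathcal A+\varepsilon^2\mathcal S=\varepsilon^2\mathcal L$, where $\mathcal L$ is the generator of (2).

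We use three standard facts about (2) and its semigroup $P_t$.

1. The process is nonexplosive, strong Feller and irreducible. Hence $\Pi$ is its only invariant probability measure, and $P_tf\to\Pi(f)$ in $L^2(\Pi)$ [15].
2. The space $C_c^\infty$ is a core for $\mathcal L$ in $L^2(\Pi)$ [16].
3. A probability measure that annihilates $\mathcal LC_c^\infty$ is invariant. This is Echeverría's theorem [11, Theorem 4.9.17].

**Step 2: the case $m=1$.** Let $H_S=p^2/2+U$. Let $\mathcal Z_g$ be the partition function of the trapped gas alone, whose density is bounded uniformly in $L$. The Peierls–Bogoliubov inequality and $w_1\ge0$ give
$$\mathcal Z\ge c\,\mathcal Z_g\operatorname{tr}e^{-\beta H_S},\qquad e^{\beta\operatorname{tr}(\rho H_S)/2}\le\frac{\operatorname{tr}e^{-\beta(H-H_S/2)}}{\mathcal Z}\le C\,\frac{\operatorname{tr}e^{-\beta H_S/2}}{\operatorname{tr}e^{-\beta H_S}} .$$
The last numerator is $O(\varepsilon^{-6})$ by the Golden–Thompson inequality. The denominator is at least $c\varepsilon^{-6}$, by Dirichlet bracketing on a unit cube in $q=\varepsilon X$. So $\operatorname{tr}(\rho H_S)\le C$.

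Consequently, along any sequence with $\varepsilon\to0$, the functionals $f\mapsto\operatorname{tr}(\rho\hat f)$ have a subsequence converging to a probability measure [17].

Theorem 2 with $\varrho=\rho$ and $t_2-t_1=\varepsilon^{-2}$ gives $\operatorname{tr}(\rho\,\widehat{\mathcal Lf})=o(1)$. Suppose the case $m=1$ failed. Choose a sequence $(\varepsilon_j,L_j)$ along which it fails, with $L_j$ so large that $\operatorname{tr}(\rho\,\widehat{\mathcal Lf})\to0$ for a countable dense set of $f$. Facts 3 and 1 identify every limit measure as $\Pi$, a contradiction. Hence
$$\operatorname{tr}(\rho\hat f)=\Pi(f)+o(1). \tag{23}$$

**Step 3: moving the Gibbs factors.** We have
$$[\hat f,\rho^\theta]=\beta\int_0^\theta\rho^{r}[H,\hat f]\rho^{\theta-r}dr .$$
One of the two exponents is at least $\theta/2$. So (19) gives $\|[\hat f,\rho^\theta]\|_{1/\theta}\le C\varepsilon J^3$. The same bound holds for $\hat f(t)$, for every $t$. Powers of $\rho$ can therefore be moved past observables with error $o(1)$, uniformly in time.

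The Weyl calculus gives $\hat f\hat g=\widehat{fg}+O(\varepsilon^2)$ in norm. Collect the factors $\sigma$ in (4), and apply the Cauchy–Schwarz inequality and (23). This yields
$$|\langle g\rangle_t|\le C\operatorname{tr}(\rho\,\hat g\hat g^*)^{1/2}+o(1)\le C\|g\|_{L^2(\Pi)}+o(1). \tag{24}$$
The bound is uniform in time, and uniform for $g$ in bounded subsets of a finite-dimensional subspace of $C_c^\infty+\mathbb C$. The constant $C$ does not depend on that subspace.

**Step 4: induction on $m$.** Let $m\ge2$. Let $t_l$ be the peak of the unimodal sequence, and $t_*$ the largest of the other times. Then $t_*$ is the time of a neighbour of $l$, and deleting $t_l$ leaves a unimodal sequence. Put $f=f_l$ and $t=t_l-t_*$.

By Step 3, we may distribute $\rho$ as factors $\rho^{1/m}$ between the observables. After a cyclic rotation the correlation equals $\langle f\rangle_{t/\varepsilon^2}+o(1)$, for a product (4) with $m-1$ letters. Its delays are $(t_*-t_j)/\varepsilon^2$ in the order $j=l+1,\dots,m,1,\dots,l-1$, and these are unimodal.

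Fix $\delta>0$. Norms in the rest of the proof are in $L^2(\Pi)$. Choose $t_0\ge1$ such that $\|P_rf-\Pi(f)\|\le\delta$ for all $r\ge t_0$.

The path $r\mapsto P_rf$ is $C^1$ in $L^2(\Pi)$ and continuous in the graph norm of $\mathcal L$. Interpolate it linearly on a fine grid, and approximate the nodes using fact 2. This gives a piecewise linear path $g_r$, $0\le r\le t_0$, in a finite-dimensional subspace of $C_c^\infty$, such that
$$g_0=f,\qquad\|g_r-P_rf\|\le\delta,\qquad\|\partial_rg_r-\mathcal Lg_r\|\le\delta/t_0 .$$

Let $r=\min(t,t_0)$. Apply Theorem 2 to $u_{t'}=g_{t-\varepsilon^2t'}$ on the interval $(t-r)/\varepsilon^2\le t'\le t/\varepsilon^2$, and bound the integrand by (24). We obtain
$$\big|\langle f\rangle_{t/\varepsilon^2}-\langle g_r\rangle_{(t-r)/\varepsilon^2}\big|\le C\delta+o(1).$$
This is uniform in $t$, because the constant in Theorem 2 does not depend on where the interval begins. There are two cases.

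*Case $t\le t_0$.* The second term is $\langle g_t\rangle_0$. Up to $o(1)$, this is the original correlation with $\hat f(t_l)$ replaced by $\hat g_t(t_*)$. Merge that observable with its neighbour at time $t_*$. The induction hypothesis, which by linearity is uniform for bounded $g_t$ in our subspace, gives
$$\mathbb E\Big[g_t(Z_{t_*})\prod_{j\ne l}f_j(Z_{t_j})\Big]+o(1).$$
By the Markov property, this is within $C\delta+o(1)$ of the required value.

*Case $t>t_0$.* By (24), the second term is within $C\delta+o(1)$ of $\Pi(f)\operatorname{tr}\varrho$. By Step 3 and the induction hypothesis, this equals
$$\Pi(f)\,\mathbb E\prod_{j\ne l}f_j(Z_{t_j})+o(1).$$
By the Markov property and the choice of $t_0$, it is again within $C\delta+o(1)$ of the required value.

The constant $C$ is independent of $\delta$. Letting $\delta\to0$ completes the proof. $\square$
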